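\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\CA}{\mathcal A}
\newcommand{\CE}{\mathcal E}
\newcommand{\CI}{\mathcal I}
\newcommand{\CN}{\mathcal N}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CO}{\mathcal O}
\newcommand{\BG}{\mathbb G}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\fka}{\mathfrak a}
\newcommand{\fkb}{\mathfrak b}
\newcommand{\fkm}{\mathfrak m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\ini}{in}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Regular formal moduli spaces of arbitrary level]{Regular formal moduli spaces of arbitrary level and functorial resolution in mixed characteristic}
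\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove functorial principalization and embedded resolution for formal schemes in mixed characteristic, when the residue characteristic exceeds a bound depending only on the ambient dimension. We deduce that, for $p$ large in terms of the rank, the products of Rapoport--Zink spaces in the arithmetic Gan--Gross--Prasad conjecture have equivariant regular models at every principal level.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In W.~Zhang's approach \cite{Z12} to the arithmetic Gan--Gross--Prasad conjecture, the local terms of a height pairing are intersection numbers on a product $\CN_{n-1,n}$ of two Rapoport--Zink (RZ) spaces. They are Euler characteristics of derived tensor products, so the product has to be regular. Rapoport, Smithling and Zhang \cite{RSZ} found a short list of parahoric levels at which it is, and stated arithmetic transfer conjectures for them. Explicit blow-ups have since added further parahoric levels \cite{ZZ,LRZ}; see also \cite{YZZ}. Ramified automorphic representations, however, call for arbitrarily deep level, where the covers are wildly ramified. Drinfeld \cite{D} found regular models for the Lubin--Tate tower, but even these have singular products.

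We construct regular models at all principal levels, once $p$ is large in terms of $n$ alone. An RZ space is a formal scheme, usually not quasi-compact, and its model must carry the action of a $p$-adic group. The mere existence of resolutions would therefore not suffice. We prove instead a mixed characteristic form of Hironaka's theorem with its \emph{functoriality}.

We now state the results. Let $O$ be a complete discrete valuation ring with uniformizer $\pi$ and algebraically closed residue field $k$ of characteristic $p$. A \emph{modification} of a formal scheme is a morphism which, over each affine open $\Spf A$, is the completion of a projective birational morphism to $\Spec A$. Regularity, divisors and generic fibers refer to these schemes. The explicit constant $p_0(N)$ is defined at the end of the introduction.

\begin{theorem}\label{main}
Let $p>p_0(N)$. Let $\CY$ be a regular formal scheme of dimension $\le N$, flat and formally of finite type over $O$, and let $D\supset V(\pi)_{\rm red}$ be a normal crossings divisor.
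\begin{enumerate}
\item[(a)] Let $\CI$ be a coherent ideal which is nonzero on every component. There is a modification $\CY'\to\CY$, an isomorphism outside $D\cup V(\CI)$, such that $\CY'$ is regular, $\CI\CO_{\CY'}$ is invertible, and the reduced preimage of $D\cup V(\CI)$ has normal crossings.
\item[(b)] Let $D=V(\pi)_{\rm red}$, and let $\CX\subset\CY$ be an $O$-flat closed formal subscheme whose generic fiber is regular of pure codimension. There is a modification $\CX'\to\CX$, an isomorphism on generic fibers, such that $\CX'$ is regular and its reduced special fiber has normal crossings.
\end{enumerate}
Both constructions commute with surjective \'etale morphisms to $\CY$. In particular, every automorphism of the data lifts.
\end{theorem}

The bound does not depend on the multiplicities of $\CI$ or on the ramification of $O$.

Now let $F/F_0$ be a quadratic extension of $p$-adic fields, and let $\CN$ be any of the regular products $\CN_{n-1,n}$ or $\widetilde\CN_{n-1,n}$ of \cite[\S\S4--7]{RSZ}. Let $J$ be the product of the two $p$-adic unitary groups acting on it. Let $M_m$ be the cover of its generic fiber of principal level $m$, with Galois group $K/K(m)$; cf.\ \S\ref{s:RZ}.

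\begin{theorem}\label{mainRZ}
Let $p>p_0(2n^2)$. For every $m$, the space $M_m$ has a regular formal model over $O_{\breve F}$, proper over $\CN$, whose reduced special fiber has normal crossings, and on which $J\times K/K(m)$ acts.
\end{theorem}

Thus the intersection numbers of \cite{RSZ} can be formed at every principal level (Remark \ref{Int}). We do not give a moduli description of these models, nor do we prove transfer identities on them. Our bound $p_0(N)$ is doubly exponential in $N$.

In mixed characteristic, resolution is known in dimension $\le3$ by Cossart--Piltant \cite{CP}, and in all dimensions up to an alteration by de Jong, Gabber and Temkin \cite{dJ,ILO,Te}. For varieties over a perfect field of characteristic large relative to the dimension, a proof of the existence of resolutions is sketched in \cite{JS}. We do not use it.

Let us describe the proof. Following Abramovich--Temkin--W{\l}odarczyk \cite{ATW} and McQuillan \cite{McQ}, we blow up an optimal weighted center. In characteristic zero they minimize the weights $w_1\ge w_2\ge\cdots$ lexicographically. In characteristic $p$ this fails: for $x^p+y^pz$ it selects a different center at every point of the $z$-axis. We minimize $\sum\theta^{i-1}w_i$ instead, where $1/p\ll\theta\ll1$. In the example this selects the axis. We show that the minimizer is unique and that the minimum is semicontinuous, as in Kempf's theory of instability \cite{Ke}.

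For this we eliminate one variable at a time by invariants of binary forms, in the spirit of Villamayor \cite{Vi} and of Kiselman's minimum principle \cite{Ki}. Since $\theta$ is small, a majority of the roots lie in one disc, which takes the place of maximal contact. Inseparability of that disc causes an error of relative size $1/p$. The Cartier operator supplies a gain which absorbs it.

This theory lives in characteristic $p$. To reach mixed characteristic we apply it on the logarithmic strata, and lift the center canonically by a weighted version of Hironaka's characteristic polyhedron \cite{H}. The blow-ups are those of Quek \cite{Q}, presented by torus actions as in W{\l}odarczyk \cite{W}.

The paper has two parts. Part 1 treats centers in characteristic $p$. Part 2 lifts them and proves the two theorems.

\subsection*{Notation}
Put $d:=3N$. For $i=d,\dots,1$ define $L_i:=3^d\prod_{i<l\le d}K_l$ and $K_i:=200dL_i$. Fix a transcendental $\theta$ with $\frac12<10^3d^2K_1\theta<1$, and put
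\[
c_i:=\theta^{i-1},\qquad \sigma:=\tfrac1{20}(\theta/5)^d,\qquad p_0(N):=\sigma^{-4}.
\]
We assume $p>p_0(N)$ throughout. Valuations are additive and real, and $v(I)$ is the minimum of $v$ on an ideal $I$. The letter $\Omega$ denotes a complete algebraically closed valued field with value group $\BR$ and with $k\subset O_\Omega$; we enlarge it freely. We write $\partial^{(\gamma)}$ for Hasse derivatives.

\part{Centers in characteristic $p$}

\section{The invariant}

Let $R=k[[x_1,\dots,x_n]]$, with maximal ideal $\fkm$. A \emph{center} is a monomial valuation $v_{y,w}$, given by coordinates $y$ and real weights $w_i\ge0$. Its \emph{support} is $V(y_i:w_i>0)$. The valuation determines the weights up to order, and any coordinates $y'$ with $v(y_i')\ge w_i$ define the same center. Put
\[
\|v\|=\|w\|:=\sum c_iw_i\quad\text{when }w_1\ge w_2\ge\cdots .
\]
This is a symmetric convex function of $w$. A center is \emph{admissible} for an ideal $I$ if $v(I)\ge1$. Define
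\[
\nu(I):=\inf\{\|v\| : v\text{ admissible}\},
\]
so that $\nu(0)=0$ and $\nu(R)=\infty$. An admissible center attaining the infimum is \emph{optimal}. Small values of $\nu$ correspond to bad singularities.

\begin{lemma}\label{restrict}
For a local homomorphism $R\to R'$ of power series rings, $\nu(IR')\le\nu(I)$. If $v_{y,w}$ is admissible and the $y_i$ of positive weight become linearly dependent in $\fkm'/\fkm'^2$, then $\nu(IR')<\|w\|$.
\end{lemma}

\begin{proof}
If the images are independent, they define an admissible center with the same weights. Otherwise order $w$ decreasingly, pad it with zeros, and let $y_j$ be the first element depending on its predecessors. Select in order a maximal independent subset of the images, and extend it to coordinates of $R'$. Give a selected $y_i$ the weight $\max(w_i,w_j/2)$, and the new coordinates the weight $w_j/2$. Every $y_i$ now has value $\ge w_i$, so this center is admissible.

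Its $i$th largest weight is $w_i$ for $i<j$, and is at most $\max(w_{i+1},w_j/2)$ for $i\ge j$. If $l$ is the last index with $w_l>w_j/2$, the norm has therefore dropped by at least $(c_l-\sum_{i>l}c_i)w_j/2>0$.
\end{proof}

\begin{lemma}\label{basic}
Let $I\ne R$.
\begin{enumerate}
\item[(i)] $\nu(I)\le\nu(I+\fkm^L)\le\nu(I)+2/L$.
\item[(ii)] $\nu(I)$ is unchanged by adjoining variables and by algebraically closed extension of $k$.
\item[(iii)] An optimal center exists. Its weights are rational and are determined by $\nu(I)$.
\item[(iv)] For bounded $n$, the values of $\nu$ satisfy the ascending chain condition.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), replace $w_i$ by $\max(w_i,1/L)$. Part (ii) follows from Lemma \ref{restrict}, and from (i) and the Nullstellensatz.

Let $w$ be a limit of the weights of a minimizing sequence. For each $L$ there are coordinates $y$ with $I\subset(y^e:w\cdot e\ge1)+\fkm^L$. By strong approximation \cite{PP}, a system of polynomial equations over $R$ which is solvable modulo every $\fkm^L$ is solvable. So the infimum is attained. In the resulting coordinates, $w$ minimizes $\sum c_iw_i$ on a rational polyhedron. The $c_i$ are linearly independent over $\BQ$, so $w$ is a vertex and is determined by $\|w\|$.

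Finally, $\nu(I)$ is the least $\|w\|$ that is admissible for the monomial ideal generated by the monomials occurring in $I$, in optimal coordinates. In any infinite sequence of monomial ideals, some member contains a later one \cite{Ma}. This gives (iv).
\end{proof}

\section{Polydiscs}

Let $R=k[[z_1,\dots,z_m]]$ and $R_i=k[[z_i,\dots,z_m]]$. A \emph{triangular system} consists of coordinates $y_i=z_i-a_i$ with $a_i$ in the maximal ideal of $R_{i+1}$. A \emph{polydisc} is a homomorphism
\[
T\colon R\to O_\Omega[[\zeta_1,\dots,\zeta_m]],\qquad T(f)=\sum_\gamma\iota(\partial^{(\gamma)}f)\,h^\gamma,\qquad h_i=b_i\zeta_i+\beta_i(\zeta_{i+1},\dots,\zeta_m).
\]
Here $\iota\colon R\to O_\Omega$ is any $k$-homomorphism, $0\ne b_i\in O_\Omega$, and $\beta_i$ is integral with $\beta_i(0)=0$. The \emph{radii} of $T$ are the $r_i:=v(b_i)$. Its \emph{valuation} $v(f)$ is the infimum of the values of the coefficients of $T(f)$.

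A triangular system satisfies $v(y_i)\le r_i$, and we call $\sum(r_i-v(y_i))$ its \emph{defect}. The \emph{depth} of $T$ at $i$ is $D_i:=r_i-\sup_y v(y_i)$.

\begin{lemma}\label{est}
Let $y$ be triangular of defect $E$, and put $\rho_i=v(y_i)$.
\begin{enumerate}
\item[(i)] In the coordinates $y$, we have $v(\partial^{(\gamma)}f)\ge v(f)-\sum\gamma_i(\rho_i+E)$. In particular $v_{y,\rho}\le v\le v_{y,\rho+E}$.
\item[(ii)] For a power $q$ of $p$, write $f=\sum_{0\le\gamma_i<q}f_\gamma^qy^\gamma$ and put $C(f):=f_{(q-1,\dots,q-1)}$. Then $q\,v(Cf)\ge v(f)-(q-1)\sum r_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take variables $g_i$ of Gauss value $\rho_i+E$, and solve $T(y_i)(\zeta+\eta)=T(y_i)(\zeta)+g_i$ for $\eta$. Descending induction on $i$ gives $v(\eta_i)\ge E-\sum_{l\ge i}(r_l-\rho_l)\ge0$. Hence $\sum T(\partial^{(\gamma)}f)g^\gamma=T(f)(\zeta+\eta)$ has value $\ge v(f)$. This proves (i).

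The map $f\,dy\mapsto C(f)\,dy$ is the iterated Cartier operator on top forms. It is independent of coordinates and commutes with Taylor expansion. Since $T^*dy=b\,d\zeta$ with $b=\prod b_i$, we get $T(Cf)=b^{1/q-1}C_\zeta(Tf)$. This proves (ii).
\end{proof}

\begin{lemma}\label{dom}
Suppose that $D:=D_1>0$, and let $y_2,\dots,y_m$ be triangular with $\sum_{i>1}(r_i-v(y_i))\le D/3$. For a suitable $y_1$, we have $v\le v_{y,u}$ with
\[
u_1=r_1-D/10,\qquad u_i=r_i+2D\quad(i>1).
\]
\end{lemma}

\begin{proof}
Choose $y_1$ with $\rho_1\ge r_1-1.01D$. Then $E\le1.35D$. Suppose that some $f$ contains a monomial $y^e$ with $u\cdot e<v(f)$. By Lemma \ref{est}(i), $g=\partial^{(0,e_2,\dots,e_m)}f$ satisfies $v(g)>u_1l$, where $l\le e_1$ is the order of $g(y_1,0,\dots,0)$. In particular $l>0$.

Replacing $g$ by a power, we may assume $1.9q\le l<2q$ for a power $q$ of $p$. Put
\[
h:=C\bigl(y_1^{2q-1-l}(y_2\cdots y_m)^{q-1}g\bigr).
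\]
Then $h(y_1,0,\dots,0)$ has order one, so $h$ is a unit times $z_1-a$ with $a\in R_2$. By Lemma \ref{est}(ii),
\[
v(h)\ge\rho_1+\tfrac lq(u_1-\rho_1)-E\ge\rho_1+0.36D>r_1-D .
\]
This contradicts the definition of $D$.
\end{proof}

\section{Elimination}

In this section $R=k[[x_1,\dots,x_n,t]]$ with $n\le d$; the parameter $t$ may be absent. Put $S_j=k[[x_j,\dots,x_n,\lambda,t]]$ with a new variable $\lambda$. Triangular systems leave $\lambda$ and $t$ unchanged.

A \emph{test center} on $S_j$ is a center $u$ given by a triangular system and weights $(u_j,\dots,u_n,u_\lambda,u_t)$ with $u_{l+1}\le K_lu_l$ for $j\le l<n$. We use formal powers $\fka=J^a$ of ideals, with $a>0$ real and $v(\fka)=a\,v(J)$. Call $\fka$ \emph{$\kappa$-semistable} if
\[
u(\fka)\le\sum_{l\ge j}c_lu_l+\kappa u_\lambda\qquad\text{for all test centers }u .
\]
On $R$, we define \emph{semistable} in the same way, omitting $\lambda$. Since $u_t$ has no cost, semistability depends only on the reduction modulo $t$.

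For $\alpha\in\Omega$ and $r\in\BR$, let $v_{\alpha,r}\bigl(\sum a_l(y-\alpha)^l\bigr):=\min(v(a_l)+lr)$.

\begin{lemma}\label{git}
Let $A$ be a $k$-algebra, and let $f_0,\dots,f_s\in A[y]$ have degree $\le m$, with $f_0$ monic of degree $m$. Let $c\in(m/2,m)$ be rational. There is a formal power $\fkb$ of an ideal of $A$ such that, for every $A\to O_\Omega$,
\[
v(\fkb)=\sup_{\alpha\in O_\Omega,\ r\ge0}\bigl(\min_lv_{\alpha,r}(f_l)-cr\bigr).
\]
\end{lemma}

\begin{proof}
Regard $f=(f_l)$ as a tuple of binary forms, and let $\ell$ be the linear form vanishing at $\infty$. For sufficiently divisible $e$, let $\fkb^e$ be generated by the values at $(f,\ell)$ of the $\mathrm{SL}_2$-invariants of bidegree $(e,e(2c-m))$. A semistable point over $\Omega$ has a translate with semistable reduction \cite{Bu,Mac}. Together with the Hilbert--Mumford criterion, this gives
\[
v(\fkb)=\sup_{g\in\mathrm{SL}_2(\Omega)}\bigl(v(gf)+(2c-m)v(g\ell)\bigr).
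\]
By the Iwasawa decomposition we may take $g$ to be $y\mapsto\alpha+by$, normalized to determinant one. With $r=v(b)$, the expression becomes $\min v_{\alpha,r}(f_l)-cr$. Because of $f_0$, this is negative if $r<0$ or $v(\alpha)<0$, and it is zero at $(0,0)$.
\end{proof}

Let $i<n$, let $y$ be triangular, and put $z=(y_{i+1},\dots,y_n,\lambda,t)$. Let $\fka=J^a$, where $J\subset S_i$ is generated by polynomials $f_l\in S_{i+1}[y_i]$ of degree $\le m$, and $f_0$ is a Weierstrass polynomial of degree $m$. Assume
\begin{equation}\label{mass}
c_i/a\in\BQ,\qquad c_i<am\le c_i+c_{i+1}K_i/4 .
\end{equation}
Apply Lemma \ref{git}, with $c=c_i/a$, to generators of the $S_{i+1}$-module spanned by the \emph{thickened} polynomials
\begin{equation}\label{thick}
\lambda^{|\gamma|}z^\gamma\partial_z^{(\gamma)}f_l .
\end{equation}
Denote the $a$th power of the result by $\fka'$.

\begin{lemma}\label{step}
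If $\fka$ is $\kappa$-semistable with $\kappa\le d/p$, then $\fka'$ is $(\kappa+1/p)$-semistable.
\end{lemma}

\begin{proof}
Let $u$ be a test center on $S_{i+1}$, with coordinates $z'$. By continuity, we may assume its weights positive and linearly independent over $\BQ$. Let $F\subset\Omega$ be the completed fraction field of $S_{i+1}$. Laurent polynomials in $z'$ are dense in it. Let $\Phi(\alpha,r)$ be $a\min v_{\alpha,r}-c_ir$, the minimum being over \eqref{thick}. We must bound $u(\fka')=\sup\Phi$.

Call the disc $(\alpha,r)$, with $r>0$, \emph{heavy} if the concave function $\Phi(\alpha,\cdot)$ is strictly increasing on $[0,r]$. It suffices to consider heavy discs. There is at most one of each radius. Indeed, if two of them branched apart, a polynomial attaining the minimum at the branch point would have more than $c_i/a>m/2$ roots in each of two directions.

So a heavy disc is Galois invariant over $F$. By Ax's theorem \cite{Ax}, every strictly larger disc meets the perfect closure of $F$. After decreasing $r$ arbitrarily little, we may thus assume that $\alpha=\sum a_\gamma z'^\gamma$ is a finite sum with exponents in $\BZ[1/p]$. Considering $f_0$ shows that $v(\alpha)>0$.

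We claim that the fractional part of $\alpha$ is small. Let $\tau$ be the substitution $z'_l\mapsto z_l'(1+\lambda\eta_l)$, where the $\eta_l\in O_\Omega$ have algebraically independent residues. It preserves values on $F$, and it moves the point $z$ within the ball $\prod z_l(1+\lambda O_\Omega)$. By Taylor's formula, the minimum over \eqref{thick} is the minimum of the values of the $f_l$ as $z$ runs through this ball. Thus $\tau$ does not change $\Phi$. The disc $(\tau\alpha,r)$ is therefore heavy too, and $v(\tau\alpha-\alpha)\ge r$.

If $\gamma$ has denominator $q>1$, the leading part of $(\tau-1)z'^\gamma$ has value $u(z'^\gamma)+u_\lambda/q$ and has degree $1/q$ in $\eta$. The leading parts of least value cannot cancel with each other or with terms from integral exponents. Hence $u(z'^\gamma)\ge r-u_\lambda/p$ for all such $\gamma$. Let $\alpha_0$ be the part of $\alpha$ with integral exponents, and let $r_0=\max(0,r-u_\lambda/p)$. Then $\Phi(\alpha,r)\le\Phi(\alpha_0,r_0)+u_\lambda/p$. It remains to show
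\begin{equation}\label{rest}
v_{\alpha_0,r_0}(\fka)-c_ir_0\le\sum_{l>i}c_lu_l+\kappa u_\lambda .
\end{equation}

If $u_{i+1}\ge K_ir_0/4$, the left side is at most $(am-c_i)r_0\le c_{i+1}u_{i+1}$. So assume $u_{i+1}<K_ir_0/4$. Absorb the polynomial part of $\alpha_0$ into $y_i$. If now $v(\alpha_0)\ge r_0$, then $v_{\alpha_0,r_0}$ is a test center, and \eqref{rest} holds. Otherwise it is the valuation of the polydisc
\[
T(z_l')=z_l'(1+\zeta_l),\qquad T(y_i)=T(\alpha_0)+b\zeta_i,\qquad v(b)=r_0,
\]
whose depth at $i$ is $D=r_0-v(\alpha_0)>0$. Lemma \ref{dom} bounds it by a center with weights $r_0-D/10$ and $u_l+2D$, which is a test center. Since $c_i/10\ge2(\sum_{l>i}c_l+\kappa)$, semistability gives \eqref{rest}.
\end{proof}

For a polydisc on $R$, put $M_j:=\max(r_j,\dots,r_n)$. Call the polydisc \emph{controlled} if its radius in $t$ is $0$ and $M_{i+1}\le L_ir_i$ for all $i<n$.

\begin{proposition}\label{descend}
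Let $I^a$ be semistable on $R$, and let $T$ be a controlled polydisc with $M_j>0$. Suppose that some triangular system $y$ has defect $E\le3d\sigma^{-1}M_j$. Extend $T$ by giving $\lambda$ center $0$ and radius $E$. Suppose that
\[
v(I^a)\ge\sum_{i<j}c_ir_i+b,\qquad0\le b\le2c_jM_j .
\]
Then every test center $u\ge v$ on $S_j$ satisfies $b\le\sum_{l\ge j}c_lu_l+\frac dp u_\lambda$.
\end{proposition}

\begin{proof}
Put $b_i=\sum_{i\le l<j}c_lr_l+b$. We show by induction on $i\le j$ that, for every $\epsilon>0$, there is an $\frac{i-1}p$-semistable $\fka_i$ on $S_i$ with $v(\fka_i)\ge b_i-\epsilon$. The case $i=j$ proves the proposition. Start with $\fka_1=I^a$.

Let $i<j$ and write $\fka_i=J^{a'}$. We first arrange \eqref{mass}. Put $H=r_i+(d+1)M_{i+1}$, so that $0<H\le K_ir_i/40$. Apply semistability to the test center in $y$ with weights
\[
u_i=r_i-3\theta H,\qquad u_l=u_t=H\quad(l>i),\qquad u_\lambda=E+H .
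\]
Since $\frac dp(E+H)<c_{i+1}H$, it gives $u(\fka_i)<c_ir_i-\epsilon\le v(\fka_i)$ for small $\epsilon$. So some $f\in J$ contains a monomial of $u$-weight $<v(f)$. Remove its variables other than $y_i$ by a Hasse derivative. Lemma \ref{est}(i) on $S_i$ and Weierstrass preparation give a Weierstrass polynomial $P$ in $y_i$ with $v(P)>u_i\deg P$.

Replace $J$ by a high power, adjusting $a'$. Add to it the least power $f_0$ of $P$ whose degree $m$ satisfies $a'mu_i\ge b_i$. This preserves semistability and the bound on $v(\fka_i)$. The number $a'm$ is arbitrarily close to $b_i/u_i$. From $c_ir_i\le b_i\le c_ir_i+4c_{i+1}H$ we get
\[
0<b_i/u_i-c_i\le8c_{i+1}H/r_i\le c_{i+1}K_i/5 .
\]
So \eqref{mass} holds after decreasing $a'$ arbitrarily little. Division by $f_0$ provides generators of degree $\le m$.

Now take $\fka_{i+1}=\fka_i'$. It is $\frac ip$-semistable by Lemma \ref{step}. Since $v(\lambda)=E$, Lemma \ref{est}(i) shows that the polynomials \eqref{thick} have value $\ge v(f_l)$. On $S_{i+1}[y_i]$, the valuation $v$ has the form $v_{\alpha,r_i}$ over a valued field containing $T(S_{i+1})$. Hence $v(\fka_{i+1})\ge v(\fka_i)-c_ir_i$ by Lemma \ref{git}.
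\end{proof}

\begin{theorem}\label{ineq}
If $I^a$ is semistable and $T$ is controlled, then
\[
v(I^a)\le\sum c_ir_i-\sigma\max_iD_i .
\]
\end{theorem}

\begin{proof}
If all depths vanish, apply Lemma \ref{est}(i) and let $E\to0$. Otherwise choose $j$ maximizing $5^jD_j$, and put $D=D_j$. Choose $y$ with $\sum_{l>j}(r_l-v(y_l))\le D/3$ and $E\le2\cdot5^dD$.

If the inequality fails, Proposition \ref{descend} applies with $b=\sum_{l\ge j}c_lr_l-c_jD/20$. Take for $u$ the center on $S_j$ given by Lemma \ref{dom}. We obtain
\[
c_jD/20\le2D\sum_{l>j}c_l+\tfrac dp(E+2D),
\]
contrary to the choice of $\theta$ and $p$.
\end{proof}

\section{General coordinates}

Semistability depends on the coordinates, and it involves weights which need not decrease. We now relate it to $\nu$. Let $R=k[[x_1,\dots,x_n]]$ with $n\le d$, and assume $k$ uncountable.

Every center $v_{z,w}$ is triangular, with decreasing weights, for the coordinates $gx$ with $g$ in a dense open subset of $\mathrm{GL}_n$. Indeed, order $w$ decreasingly and suppose that each $(z_1,\dots,z_i,x_{i+1},\dots,x_n)$ is a coordinate system. Then there is a triangular system with $y_i\in(z_1,\dots,z_i)$, and it defines the same center.

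\begin{theorem}\label{generic}
Let $I\ne0,R$ be defined over a countable algebraically closed field $k_0\subset k$. If $g\in\mathrm{GL}_n(k)$ is generic over $k_0$, then $I^{\nu(I)}$ is semistable for the coordinates $gx$.
\end{theorem}

\begin{proof}
Replacing $I$ by $I+\fkm^L$ and letting $L\to\infty$, we may assume $I\supset\fkm^L$. Admissible centers then have positive weights, and admissibility depends only on the $L$-jets of the coordinates. Rename $gx$ as $x$.

Let $\mu$ be the minimum of $\sum c_iu_i$ over admissible test centers. It is attained by some $v_{y,r}$ with $r$ rational. Then $I^\mu$ is semistable. An optimal center defined over $k_0$ is a test center, so $\mu\le\nu(I)$. It suffices to show that $r$ is decreasing, for then $\mu=\|r\|\ge\nu(I)$. By constructibility, an admissible triangular center with weights $r$ exists for \emph{every} matrix generic over $k_0$, over any algebraically closed extension.

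\smallskip
\emph{Step 1: $r_{j+1}\le2r_j$ for all $j$.} Let $j$ be the first index for which this fails. Apply to $x_j,\dots,x_n$ a matrix generic over $k$, and let $y'$ be the corresponding admissible system. The equations $y'_{j+1}=\dots=y'_n=0$ define a line in the space of $x_j,\dots,x_n$, generic over $k$. Take a point $\xi$ on it of value $r_j$.

Define a polydisc by $x_l\mapsto\xi_l+b\zeta_l$ for $l\ge j$, with $v(b)=M_j$, and by $y_i'\mapsto b_i\zeta_i$ for $i<j$, with $v(b_i)=r_i$. It is controlled, by the choice of $j$ and the definition of the $L_i$. We have $v(y_l')\ge r_l$ for all $l$, so $v(I^\mu)\ge\mu=\sum c_lr_l$. By Theorem \ref{ineq}, its depths are at most $2M_j/\sigma$.

So Proposition \ref{descend} applies, with $E\le3dM_j/\sigma$. As the line is generic, $v$ is bounded on $S_j$ by the center with weights $(r_j,\dots,r_j,E)$. Therefore
\[
\sum_{l\ge j}c_lr_l\le r_j\sum_{l\ge j}c_l+\tfrac dpE .
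\]
Since $M_j\le r_j\prod K_l$, this forces $r_{j+1}\le2r_j$, a contradiction.

\smallskip
\emph{Step 2: an additive group action.} Suppose from now on that $r_i<r_{i+1}$. We may assume that $y_i$ does not involve $x_{i+1}$. Grade $k[Y_1,\dots,Y_n]$ by $r$. Consider the automorphisms
\[
\psi(Y_l)=Y_l+P_l\quad(l\ne i+1),\qquad\psi(Y_{i+1})=Y_{i+1}+sY_i+P_{i+1},
\]
where $P_l$ is a combination of non-constant monomials of weight $<r_l$ in the variables of index $>l$, and $P_i$ does not involve $Y_{i+1}$. Let $H$ be the reduced group of those which fix the weight one part of every element of $I$. The grading contracts $H$ to the identity, so $H$ is connected.

We claim that $H\ne1$. Vary the coordinates by $x_{i+1}\mapsto x_{i+1}+sx_i$. The admissible systems form a constructible family dominating the $s$-line. After moving $x$ to a very general member, we find admissible systems $y(t)$ over $k[[t]]$ with $y(0)=y$ and $s(t)$ non-constant.

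Let $\tau$ be the maximum of $(r_l-r\cdot e)/h$ over the monomials $t^hy^e$ occurring in the $y_l(t)-y_l$. It is positive, because of the term $s(t)y_i$ in $y_{i+1}(t)$. Give $t$ the weight $\tau$. For $f\in I$, the weight one part is free of $t$ both in the coordinates $y$ and in the coordinates $y(t)$. So the initial forms of the $y_l(t)$, evaluated at $t=1$, give a non-trivial element of $H$.

Next we attach polydiscs to $H$. Fix $b\in\Omega$ with $v(b)=1$, with compatible roots. Let $\delta>0$ be small. Given $\psi\in H(\Omega)$ with coefficients of value $\ge-O(\delta)$, and $\epsilon_l\in O_\Omega$ of value $O(\delta)$, put
\begin{equation}\label{orbit}
T(y_l)=b^{r_l}\,\psi(Y_l)\big|_{Y=(\epsilon_1\zeta_1,\dots,\epsilon_n\zeta_n)} .
\end{equation}
Then $v(I)\ge1$: the weight one parts are invariant, and the weights of all other monomials are bounded away from $1$. We will also use the following observation.
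\begin{quote}
$(*)$ Suppose that $v$ is monomial, with weights in $r+[0,O(\delta)]$, on the variables of index $>l$, apart from variables of value $>r_l$. Then every series in the variables of index $>l$ has value either $\ge r_l$ or $\le r_l-\eta$, with $\eta>0$ independent of $\delta$. So if $v(y_l)<r_l$, no triangular change increases $v(y_l)$.
\end{quote}

Suppose that $1\ne\psi\in H(k)$ has $s=0$. Conjugate $\psi$ by the grading so that its nonzero coefficients in the $P_l$ have small negative values, and take all $\epsilon_l=1$. Then \eqref{orbit} is a controlled polydisc of radii $r$. By $(*)$, it has positive depth at the last $l$ with $P_l\ne0$. This contradicts Theorem \ref{ineq}.

Thus the homomorphism $s\colon H\to\BG_a$ is injective on points. It follows that $H=\{\psi_s\}\cong\BG_a$, where $\psi_{s+s'}=\psi_s\psi_{s'}$ and the $P_l$ are polynomials in a $p$-power root of $s$.

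\smallskip
\emph{Step 3: degree bounds.} Order the indices $l\ge i$ by $o(i+1)=1$, $o(i)=2$, and $o(l)=l-i+1$ for $l\ge i+2$. Put $t_l=2d(o(l)-1)$, and set $\deg Y_l=-t_l$ for $l\ge i+2$.

For $1\le e\le d+1$, let $T_e$ be \eqref{orbit} with $v(s)=-e\delta$, with $v(\epsilon_l)=t_l\delta$ for $l\ge i+2$, and with $\epsilon_l=1$ otherwise. After an integral linear change of $\zeta_i,\zeta_{i+1}$, this is a controlled polydisc with radii
\[
r_l\ \ (l<i),\qquad r_i+e\delta,\qquad r_{i+1}-e\delta,\qquad r_l+t_l\delta\ \ (l\ge i+2).
\]
By Theorem \ref{ineq}, its depths are at most $5d^2\delta/\sigma$.

We show, by descending induction on $o(l)$, that $\deg P_l\le-t_l$ when $\deg s=o(l)$. Set $\deg s=o(l)+\frac12$ and suppose that $\deg P_l>-t_l$. The group law reads
\[
P_l(s+s',Y)=P_l(s',Y)+P_l(s,\psi_{s'}Y),
\]
with the extra term $sP_i(s',Y)$ if $l=i+1$. By induction, the extra term has negative degree, and $\psi_{s'}$ changes the variables of $P_l$ only by terms of lower degree. So the top degree part of $P_l$ is additive in $s$.

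It therefore contains a term $s^qM$ with $q\in p^\BZ$. Here $\deg M\le-t_l-2d$, so $q>1$, and hence $q\ge p$. When $\deg s=o(l)+1$, this term has degree $>p/2-t_l$. By $(*)$ and the induction hypothesis, $T_{o(l)+1}$ has depth at least $(p/2-3d^2)\delta$ at $l$. This exceeds $5d^2\delta/\sigma$, a contradiction.

\smallskip
\emph{Step 4: conclusion.} Consider $T_1$, with $s$ a Gauss point over the field generated by the $b^{r_l}$ and the $\epsilon_l$. By Step 3, the leading terms of $T_1(y_i)$, $T_1(y_{i+1})$ and $T_1(y_l)$, for $l\ge i+2$, are multiples of $\zeta_i$, $s\zeta_i$ and $\zeta_l$. So on $S_i$ the valuation $v$ is the test center with weights $r_i$, $r_{i+1}-\delta$, $r_l+t_l\delta$ and $E$. We may take $E\le6d^3\delta/\sigma$. Proposition \ref{descend} gives
\[
c_{i+1}\delta\le\sum_{l\ge i+2}c_lt_l\delta+\tfrac dpE,
\]
which is false. Hence $r$ is decreasing.
\end{proof}

\section{Optimal centers}

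Let $v_{y,w}$ be admissible for $I$. Write $X$ for its coordinates of positive weight and $z$ for the others. Let $\ini(I)\subset k[[z]][X]$ be generated by the weight one parts of the elements of $I$. We write $\nu(\fka,\xi)$ for the invariant of an ideal $\fka$ in the complete local ring at a point $\xi$.

\begin{theorem}\label{local}
In at most $d$ variables, the following hold.
\begin{enumerate}
\item[(i)] A proper ideal $I$ has exactly one optimal center.
\item[(ii)] For this center, $\nu(\ini(I),0)=\nu(I)$.
\item[(iii)] Let $\fka\subsetneq k[[z]][X]$ be homogeneous for positive integral degrees of the $X_i$. Let $\xi$ be a $k$-point with $z=0$ and $\nu(\fka,\xi)\le\nu(\fka,0)$. Then equality holds. Moreover, the optimal center at $0$ has homogeneous coordinates, and those of positive weight vanish at $\xi$.
\item[(iv)] Let $A$ be a finitely generated $k$-algebra and $I\subset A[[x]]$ an ideal. The sets $\{\nu(I_a)\le\nu_0\}$ and $\{\nu(I_a)<\nu_0\}$ of closed points $a\in\Spec A$ are closed.
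\end{enumerate}
\end{theorem}

By Lemma \ref{basic}(ii), we may assume $k$ uncountable.

\begin{lemma}\label{special}
Let $\iota\colon R\to K$ be either a $k$-homomorphism from $R=k[[x]]$ to a field, or the map $k[[x,t]]\to k((t))$ sending $x$ to $0$. Let $\nu_0=\nu(I\bmod t)<\infty$. Let $v$ be a center over $K$, admissible for the Taylor expansion of $I$ in $x$ at $\iota$, with $\|v\|\le\nu_0$. Then $\|v\|=\nu_0$, and $v|_R$ is a center with the same positive weights, in coordinates $(y,t)$ with $t$ of weight zero.
\end{lemma}

\begin{proof}
The case $\nu_0=0$ is trivial. Otherwise choose very general linear coordinates $x$. Then $I^{\nu_0}$ is semistable by Theorem \ref{generic}, and $v$ is triangular with decreasing weights $w$.

Give $K$ the trivial valuation. Send the coordinates of $v$ to $b_i\zeta_i$ with $v(b_i)=w_i$; in the second case also substitute $t\mapsto t+\zeta_t$ in the coefficients. This is a controlled polydisc with valuation $v|_R$. Theorem \ref{ineq} shows that $\|v\|=\nu_0$ and that all depths vanish. The values of $v$ form a discrete set, so some triangular system has defect zero. Now apply Lemma \ref{est}(i).
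\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
We first note that a homogeneous ideal has a homogeneous optimal center. Translate any optimal center by the generic element of $\BG_m$ and apply Lemma \ref{special}. The resulting valuation of $f$ is the minimum of its values on the homogeneous parts of $f$. So its coordinates can be chosen homogeneous.

(ii) Let $v_{y,w}$ be any optimal center, and let $u$ be a homogeneous optimal center of $\ini(I)$. Both are monomial in the coordinates of $u$. For small $\delta>0$, the weights $w+\delta u$ give $I$ a value $\ge1+\delta$. Hence $(1+\delta)\|w\|\le\|w\|+\delta\|u\|$, so $\|u\|\ge\|w\|$. The reverse inequality is clear.

(i) Let $v=v_{x,w}$ and $v'$ be optimal, and let $\ell w$ be integral. The series $t^{-\ell}f(t^{\ell w}x)$, for $f\in I$, generate an ideal of $k[[x,t]]$ with reduction $\ini(I)$. The translate of $v'$ is admissible for it over $k((t))$. By (ii) and Lemma \ref{special}, this translate has coordinates $(y,t)$ in $k[[x,t]]$.

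It is homogeneous for $\deg x=\ell w$ and $\deg t=-1$. So we may take $y_l=t^{-e_l}g_l(t^{\ell w}x)$, where the $v$-initial forms of the $g_l\in k[[x]]$ are coordinates. Then $v$ and $v'$ are both monomial in $g$. Their weight vectors are permutations of each other, by Lemma \ref{basic}(iii). If they differed, their average would be admissible and of smaller norm.

(iii) Translate the optimal center at $\xi$ to the generic point $\iota$ of the orbit $\BG_m\xi$. By Lemma \ref{special}, it restricts to the optimal center at $0$. The coordinates of positive weight thus vanish at $\iota$. Being homogeneous, they vanish at $\xi$.

(iv) The function $\nu(I_a+\fkm^L)$ is constructible and takes finitely many values. Along a formal curve $A\to k[[t]]$, its generic optimal center is defined over $k((t))$ after a finite extension. By Lemma \ref{special}, the function does not increase under specialization. So it is lower semicontinuous, and so is its uniform limit $\nu(I_a)$. This treats the first set. The second is of the same form, by Lemma \ref{basic}(iv).
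\end{proof}

\part{Mixed characteristic}

\section{Logarithmic centers}

Let $Y$ be an excellent flat $O$-scheme of dimension $\le d$. Let $D\supset V(\pi)_{\rm red}$ be a divisor such that $(Y,D)$ is \emph{toroidal}, i.e.\ log regular \cite{Ka} for the divisorial log structure. Fix a closed subset $Y_0\subset V(\pi)$ along which the completion of $Y$ is formally of finite type over $O$. A \emph{point} will mean a closed point of $Y_0$.

At a point $y$, let $R$ be the henselian or the complete local ring. Choose a chart $P\to R$, $\beta\mapsto t^\beta$, with $P$ sharp, and put $P_+=P\smallsetminus\{0\}$. The ring $R/(P_+)$ of the stratum is regular. It has characteristic $p$, because $\pi$ is a monomial times a unit. For an ideal $I\subset\CO_Y$, define $\nu(y)$ to be the invariant of the image of $I$ in the completion of $R/(P_+)$.

\begin{lemma}\label{lsc}
The function $\nu$ commutes with strict smooth morphisms. The sets $\{\nu\le\nu_0\}$ and $\{\nu<\nu_0\}$ are closed.
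\end{lemma}

\begin{proof}
The first claim is Lemma \ref{basic}(ii). For the second, it suffices to show that $\nu\ge\nu(y)$ near $y$. Work \'etale locally, on a component $Z$ of $V(\pi)_{\rm red}$. There is a face $Q$ of $P$ and a map $Z\to\Spec k[Q][z]$ which is an isomorphism on complete local rings at $y$; here the $z$ are coordinates on the stratum. After completing along $Y_0$, this map is formally \'etale near $y$.

So the restrictions of $I$ to the fibers of $Z\to\Spec k[Q]$ form a family as in Theorem \ref{local}(iv). The fiber through $y$ is its stratum. The fiber through any other point lies in the stratum of that point. Conclude by Lemma \ref{restrict}.
\end{proof}

Suppose that $\nu(y)=\nu_0<\infty$. Write the positive weights of the optimal center as $w_i=m_i/\ell$, for $1\le i\le j$, with $\ell$ the least common denominator. These integers depend only on $\nu_0$. Let $x_1,\dots,x_j\in R$ lift coordinates of these weights. Let $P_\BR$ be the cone spanned by $P$, and let $\Delta\subset P_\BR\smallsetminus\{0\}$ be a rational polyhedron, possibly empty, with $\Delta+P_\BR=\Delta$.

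The \emph{logarithmic center} attached to these data is the graded algebra
\[
\CA(x,\Delta):=R\bigl[s,\ X_i=x_is^{-m_i},\ t^\beta s^{-a}\ (a>0,\ \beta\in P\cap a\Delta)\bigr]\subset R[s^{\pm1}],\qquad\deg s=-1 .
\]
It is \emph{admissible} if $Is^{-\ell}\subset\CA$. Let $P'$ be the fine saturated monoid generated by $P$, $s$ and the $t^\beta s^{-a}$. Then $\CA=R\otimes_{\BZ[P][x]}\BZ[P'][X]$. This is log smooth over the log regular ring $(R,P\oplus\mathbb N^j)$, so it is log regular with chart $P'\oplus\mathbb N^j$, and hence also with chart $P'$.

The \emph{blow-up} is $B:=\Spec\CA\smallsetminus V(\CA_{>0})$, with the log structure $P'$, the ideal $Is^{-\ell}\CO_B$, and the preimage $B_0$ of $Y_0$. The group $\BG_m$ acts on $B$ with finite stabilizers, and the quotient is projective and birational over $\Spec R$ (unless $j=0$ and $\Delta=\emptyset$). We call an admissible center \emph{good} if $\nu>\nu_0$ at all points of $B$ over $y$.

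The points over $y$ have $s=0$. They lie on strata indexed by the faces $Q$ of $P'$ which are cones over compact faces of $\Delta$, including $Q=0$. After completing $R$, the closure of such a stratum is
\[
\Spec k[[z]][X]\otimes k[Q],\qquad k[[z]]=R/(x,P_+).
\]
For $Q=0$, the ideal restricts to $\ini(I)$, and $X\ne0$ on $B$. Theorem \ref{local}(i)--(iii) therefore gives
\begin{equation}\label{drop}
\nu>\nu_0\quad\text{on the stratum $Q=0$ of $B$.}
\end{equation}
For a vertex $\delta$ of $\Delta$, we have $k[Q]=k[\tau]$, and the ideal restricts to a homogeneous ideal $I_\delta\subset k[[z]][X,\tau]$. Its reduction modulo $\tau$ is $\ini(I)$. So $\nu(I_\delta,0)\ge\nu_0$ by Lemma \ref{restrict}. Call $\delta$ \emph{solvable} if $\nu(I_\delta,\xi)\le\nu_0$ at some point $\xi$ with $z=0$ and $\tau\ne0$.

\begin{proposition}\label{good}
A good center is contained in every admissible logarithmic center. In particular, it is unique. If $\dim Y<d$, a good center exists over the henselian local ring.
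\end{proposition}

\begin{proof}
We first take $R$ complete. By the flatness of log regular rings along monomial ideals \cite[\S6]{Ka}, every ideal of $R$ lies in a smallest ideal generated by monomials $x^\alpha t^\beta$. So for given $x$ there is a smallest admissible polyhedron $\Delta(x)$. It is generated by the points $\beta/(\ell-m\cdot\alpha)$, where $x^\alpha t^\beta$ runs through those generators with $m\cdot\alpha<\ell$. Its vertices lie in $\frac1{\ell!}P$.

\smallskip
\emph{Minimality.} Let $\CA(x,\Delta)$ be good and $\CA(x',\Delta')$ admissible. A vertex of $\Delta$ outside $\Delta(x)$ would be solvable, so $\Delta=\Delta(x)$. By Theorem \ref{local}(i), $x$ and $x'$ define the same center on the stratum. So there is a smallest $\Delta''\supset\Delta'$ such that all $X_i$ lie in $\CA(x',\Delta'')$. Successive substitution gives $\CA(x',\Delta'')=\CA(x,\Delta'')$, and hence $\Delta\subset\Delta''$. It suffices to prove that $\Delta''=\Delta'$.

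Let $\delta\notin\Delta'$ be a vertex of $\Delta''$. The generators of $I_\delta$ are then polynomials in $X'$ free of $\tau$. So $v_{X',w}$ is admissible for $I_\delta$, and $\delta$ is solvable. By goodness $\delta\notin\Delta$, so $v_{X,w}$ is admissible as well. Both centers are optimal, hence equal. Being homogeneous of degree $m_i$, each $X_i$ is then a polynomial in $X'$ free of $\tau$. This contradicts the minimality of $\Delta''$.

\smallskip
\emph{Solving a vertex.} Let $\delta$ be a solvable vertex of $\Delta(x)$. By Theorem \ref{local}(iii), $\nu(I_\delta,0)=\nu_0$. So the optimal center of $I_\delta$ has weights $w$, and it has homogeneous coordinates $X_i'$. By Lemma \ref{restrict}, these remain independent modulo $\tau$, where they define the optimal center of $\ini(I)$. After a graded coordinate change, we may thus assume $X_i'\equiv X_i\bmod\tau$.

Lift the $X_i'$ to elements $x_i'\in R$ by replacing $X$ with $x$ and $\tau=t^\beta s^{-a}$ with $t^\beta$. The generators of $I_\delta$ have degree $\ell$, so by admissibility they are polynomials in $X'$ free of $\tau$. Hence $\Delta(x')\subset\Delta(x)$ and $\delta\notin\Delta(x')$. Moreover, $x'\equiv x\bmod t^\beta$, where $\beta=a\delta$ with $a\ge1$.

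Fix a linear form which is positive on $P_+$, and always solve a solvable vertex on which it is least. Each point of $\frac1{\ell!}P$ is solved at most once. So either the process stops, or the solved vertices tend to infinity and the $x$ converge. In the second case, each vertex of the limit polyhedron is already a vertex, with the same $I_\delta$, at all late stages. In both cases we obtain $x$ such that $\Delta(x)$ has no solvable vertex.

\smallskip
\emph{This center is good.} Suppose that $\nu(b)\le\nu_0$ at a point $b$ over $y$ on the stratum $Q$. Let $W\subset\mathbb A^j\times\Spec k[Q]$ be the locus where $z=0$ and $\nu\le\nu_0$. By Lemma \ref{lsc} on $\Spec\CA$, it is a closed cone. By \eqref{drop}, it is finite over $\Spec k[Q]$.

By Artin approximation, the stratum carries an admissible center of norm $\nu(b)$ on an \'etale neighborhood of $b$. Applying Lemma \ref{lsc} at the vertex of the cone, we see that $\nu(b)\ge\nu_0$. So this center has weights $w$. Its support has codimension $j$, and $\nu\le\nu_0$ along it. Thus $\dim_bW\ge\operatorname{rk}Q$, and $W$ surjects onto $\Spec k[Q]$. As $Q\ne0$, this produces a solvable vertex, a contradiction.

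\smallskip
\emph{Algebraization.} Excellent henselian local rings have the approximation property \cite{Po}. So there are henselian $x'$ close to $x$ such that $\CA(x',\Delta(x))$ is admissible. The proof of minimality shows that after completion it equals $\CA(x,\Delta(x))$.
\end{proof}

Now let $\nu_0$ be a finite value of the invariant with $\nu\ge\nu_0$ on $Y_0$. At points with $\nu>\nu_0$, we declare the good center to be $R[s^{\pm1}]$.

\begin{corollary}\label{glue}
If $\dim Y<d$, the good centers are the stalks of a graded algebra on the completion of $Y$ along $Y_0$, whose graded pieces are coherent ideals. Its pullback under a strict smooth morphism is again good.
\end{corollary}

\begin{proof}
Spread the good center at $y$ to an admissible center on an \'etale neighborhood. The locus $\{\nu\le\nu_0\}\subset B_0$ is closed and $\BG_m$-stable, so its image in $Y_0$ is closed. After shrinking, it is empty. Off the support of the center, $B=Y\times\BG_m$, so $\nu>\nu_0$ there. On the support, admissibility gives $\nu=\nu_0$, and the center is good. These local centers agree on overlaps by uniqueness, and they descend on each infinitesimal neighborhood of $Y_0$. The last claim follows from Lemma \ref{lsc}.
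\end{proof}

\section{Proof of Theorem \ref{main}}

We use two published results. Let a torus $T$ act on a toroidal scheme with an affine quotient morphism. By Abramovich--Temkin \cite[Ths.~1.1.1--1.1.3]{AT}, there is an equivariant modification whose quotient is toroidal and projective over the old quotient; the boundary is enlarged by the exceptional divisor. This \emph{torification} is functorial for surjective strict morphisms which are pulled back from the quotients. By its construction, it is an isomorphism where the boundary is empty and the action is free. Second, a toroidal scheme has a functorial projective resolution with normal crossings boundary, which is an isomorphism off the boundary \cite[Exp.~VIII, \S3.4]{ILO}.

Let $\CY=\Spf A$ be affine, let $Y=\Spec A$, and let $Y_0$ be cut out by an ideal of definition. Let $I$ correspond to $\CI$ in case (a), and to $\CX$ in case (b). We construct a sequence of toroidal schemes $B\to Y$, starting with $B=Y$. Each carries an invariant ideal and a generically free action of a split torus $T$ with finite stabilizers, such that $B/T$ is projective and birational over $Y$.

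Given $B$, let $\nu_0$ be the minimum of $\nu$ on $B_0$, and suppose that it is finite. The dimension of $B$ grows with each step, so we must first cut it down.

\begin{lemma}\label{slice}
Every point of $B_0$ has a $T$-stable neighborhood of the form $T''\times U$, where $T=T'\times T''$ and $\operatorname{rk}T'\le N$. In particular $\dim U\le2N$.
\end{lemma}

\begin{proof}
The stabilizer $\mu$ acts faithfully on the complete local ring. This ring is topologically generated by $\mu$-eigenvectors of three kinds: a chart $P$, coordinates on the orbit, and at most $N-\operatorname{rk}P$ further coordinates on the stratum. Those on the orbit have weight zero. So $X^*(\mu)$ is generated by $N$ elements.

The kernel of $X^*(T)\to X^*(\mu)$ therefore contains a direct summand $X^*(T'')$ of corank $\le N$. These characters extend from the orbit to semi-invariant units on a $T$-stable neighborhood. They define an equivariant map to $T''$. Take for $U$ its fiber over $1$.
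\end{proof}

Corollary \ref{glue} gives a good center on each $U$. By uniqueness it is invariant under $T'(O)$, hence under $T'$. For two such slices, $U_1\times_{[B/T]}U_2$ is smooth over both and has dimension $\le3N=d$. So the two pullbacks agree by Proposition \ref{good}.

We obtain a $T$-equivariant center on the completion of $B$ along $B_0$. The stack $[B/T]$ is proper over $A$, so the center is algebraic by Grothendieck's existence theorem \cite[Th.~1.4]{Ol}. Replace $B$ by its blow-up and $T$ by $T\times\BG_m$. Every non-empty closed $T$-stable subset meets $B_0$, so the new scheme is toroidal everywhere. The minimum of $\nu$ has strictly increased. By Lemma \ref{slice} and Lemma \ref{basic}(iv), this can happen only finitely often.

\smallskip
(a) The process ends with the unit ideal. Then $I\CO_B$ is generated by a monomial in the successive variables $s$, and the boundary of $B$ is the preimage of $D\cup V(I)$. Off this set, $B\to Y$ is a $T$-torsor. Torify, take the quotient, and resolve, to obtain $Y'\to Y$. Locally on the quotient, one of the generators of $I$ generates $I\CO_B$, and the ratios of the others to it are invariant. So $I\CO_{Y'}$ is invertible.

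\smallskip
(b) Let $e$ be the codimension, and put $\nu_e=c_1+\dots+c_e$. We stop as soon as $\nu\ge\nu_e$ on $B_0$. Until then, every center lies in the special fiber. Indeed, if $\Delta=\emptyset$, then $V(x)$ meets the generic fiber. There $V(I)$ is regular of codimension $e$ and $I\subset(x_i:w_i\ge1)+(x)^2$. So at least $e$ weights are $\ge1$, and $\nu_0\ge\nu_e$.

When we stop, the ideal contains, at each point of its zero locus, $e$ elements which are part of a coordinate system of the stratum. Otherwise the weights $(1,\dots,1,\frac12,\dots,\frac12)$, with $e-1$ ones, would be admissible, and their norm is less than $\nu_e$. These $e$ elements cut out a toroidal, hence normal, subscheme of codimension $e$. It contains the closure $X_B$ of the generic fiber of $V(I)$, so the two agree near each point of $X_B$. Thus $X_B$ is toroidal, with the special fiber as boundary. Torify it, take the quotient, and resolve.

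\smallskip
A surjective \'etale morphism of affine formal schemes is faithfully flat, strict, and an isomorphism on complete local rings at points. It therefore preserves $\nu$, its minimum, the good centers, and the two final steps. This proves functoriality.

For general $\CY$, apply the construction to the disjoint union $\mathcal U$ of a finite affine cover. An affine open $\mathcal V$ in an overlap gives two surjective \'etale maps $\mathcal U\amalg\mathcal V\to\mathcal U$. So the two modifications of $\mathcal V$ are isomorphic. Isomorphisms of modifications are unique, so they glue.\qed

\begin{remark}\label{cocompact}
The last paragraph also applies when $\CY$ is only locally formally of finite type, provided that a group $\Gamma$ acts on the data and the translates of finitely many affine opens cover $\CY$. Take for $\mathcal U$ the disjoint union of these opens. The resulting modification is $\Gamma$-equivariant.
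\end{remark}

\section{Formal moduli spaces of arbitrary level}\label{s:RZ}

Let $O=O_{\breve F}$, and let $\varpi$ be a uniformizer of $F_0$. The spaces $\CN$ in Theorem \ref{mainRZ} have dimension $2(n-1)$, and are formally smooth or semistable over $O$ \cite[\S\S4--7]{RSZ}. The group $J$ has finitely many orbits on the set of irreducible components of $\CN_{\rm red}$ \cite{RZ}, and these components are of finite type.

Let $X^\flat$ and $X$ be the universal $p$-divisible groups of the two factors, and let $\overline\CE$ be the conjugate of the canonical lift. They are formal groups of dimensions $n-1$, $n$ and $1$. Put
\[
\CX_m:=X^\flat[\varpi^m]^{n-1}\times_\CN X[\varpi^m]^n\times_\CN\overline\CE[\varpi^m].
\]
This is finite and flat over $\CN$, and \'etale over the generic fiber. The principal level cover $M_m$ is the open and closed locus in its generic fiber where the points define a level structure, i.e.\ are $O_F/\varpi^m$-bases compatible with the polarizations. The level group $K$ is the stabilizer of this locus in $\mathrm{GL}_{n-1}(O_F)\times\mathrm{GL}_n(O_F)\times O_F^\times$, and $K(m)$ is its principal congruence subgroup.

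\begin{proof}[Proof of Theorem \ref{mainRZ}]
For every $m$, the formal scheme $\CX_m$ is closed in the same product of formal groups
\[
\CY:=(X^\flat)^{n-1}\times_\CN X^n\times_\CN\overline\CE .
\]
This is formally smooth over $\CN$. So it is regular, with normal crossings special fiber, of dimension
\[
2(n-1)+(n-1)^2+n^2+1=2n^2 .
\]
It has the same underlying space as $\CN$, and $J\times K$ acts on the pair $(\CY,\CX_m)$. Theorem \ref{main}(b) and Remark \ref{cocompact} give an equivariant regular modification $\CX_m'\to\CX_m$ with the same generic fiber. Since $\CX_m'$ is normal, the closure $\mathcal M_m$ of $M_m$ is open and closed in it. The group $K(m)$ acts trivially on the generic fiber, hence on $\mathcal M_m$.
\end{proof}

\begin{remark}\label{Int}
Let $\Delta\subset\CN$ be the arithmetic diagonal cycle of \cite{RSZ}. Let $\Delta_m\subset\mathcal M_m$ be the closure of a union of components of its preimage in $M_m$. Suppose that $g\in J$ is such that $\Delta\cap g\Delta$ is a proper scheme. Since $\mathcal M_m\to\CN$ is proper, so is $\Delta_m\cap(g,h)\Delta_m$ for every $h\in K$. By regularity, the intersection number
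\[
\mathrm{Int}_m(g,h):=\chi\bigl(\mathcal M_m,\ \CO_{\Delta_m}\otimes^{\mathbb L}\CO_{(g,h)\Delta_m}\bigr)
\]
is therefore a well-defined integer.
\end{remark}

\begin{remark}
The proof applies to any RZ space of connected $p$-divisible groups which has, at one level, a regular model with normal crossings reduced special fiber. The bound on $p$ depends only on the dimension of the space and the height of the group.
\end{remark}

\begin{thebibliography}{ATW}
\bibitem[AT]{AT} D. Abramovich, M. Temkin, \emph{Torification of diagonalizable group actions on toroidal schemes}, J. Algebra 472 (2017).
\bibitem[ATW]{ATW} D. Abramovich, M. Temkin, J. W{\l}odarczyk, \emph{Functorial embedded resolution via weighted blowings up}, Algebra Number Theory 18 (2024).
\bibitem[Ax]{Ax} J. Ax, \emph{Zeros of polynomials over local fields---the Galois action}, J. Algebra 15 (1970).
\bibitem[Bu]{Bu} J.-F. Burnol, \emph{Remarques sur la stabilit\'e en arithm\'etique}, Int. Math. Res. Not. (1992).
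\bibitem[CP]{CP} V. Cossart, O. Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra 529 (2019).
\bibitem[dJ]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).
\bibitem[D]{D} V. Drinfeld, \emph{Elliptic modules}, Mat. Sb. 94 (1974).
\bibitem[H]{H} H. Hironaka, \emph{Characteristic polyhedra of singularities}, J. Math. Kyoto Univ. 7 (1967).
\bibitem[ILO]{ILO} L. Illusie, Y. Laszlo, F. Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque 363--364 (2014).
\bibitem[JS]{JS} \emph{Resolution of singularities in large characteristic}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.
\bibitem[Ka]{Ka} K. Kato, \emph{Toric singularities}, Amer. J. Math. 116 (1994).
\bibitem[Ke]{Ke} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).
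\bibitem[Ki]{Ki} C. Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. 49 (1978).
\bibitem[LRZ]{LRZ} Y. Luo, M. Rapoport, W. Zhang, \emph{More regular formal moduli spaces and arithmetic transfer conjectures: the ramified quadratic case}, arXiv:2507.01395.
\bibitem[Ma]{Ma} D. Maclagan, \emph{Antichains of monomial ideals are finite}, Proc. Amer. Math. Soc. 129 (2001).
\bibitem[Mac]{Mac} M. Maculan, \emph{Height on GIT quotients and Kempf--Ness theory}, arXiv:1411.6786.
\bibitem[McQ]{McQ} M. McQuillan, \emph{Very functorial, very fast, and very easy resolution of singularities}, Geom. Funct. Anal. 30 (2020).
\bibitem[Ol]{Ol} M. Olsson, \emph{On proper coverings of Artin stacks}, Adv. Math. 198 (2005).
\bibitem[PP]{PP} G. Pfister, D. Popescu, \emph{Die strenge Approximationseigenschaft lokaler Ringe}, Invent. Math. 30 (1975).
\bibitem[Po]{Po} D. Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. 104 (1986).
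\bibitem[Q]{Q} M. H. Quek, \emph{Logarithmic resolution via weighted toroidal blow-ups}, Algebr. Geom. 9 (2022).
\bibitem[RSZ]{RSZ} M. Rapoport, B. Smithling, W. Zhang, \emph{Regular formal moduli spaces and arithmetic transfer conjectures}, Math. Ann. 370 (2018).
\bibitem[RZ]{RZ} M. Rapoport, Th. Zink, \emph{A finiteness theorem in the Bruhat--Tits building: an application of Landvogt's embedding theorem}, Indag. Math. 10 (1999).
\bibitem[Te]{Te} M. Temkin, \emph{Tame distillation and desingularization by $p$-alterations}, Ann. of Math. 186 (2017).
\bibitem[Vi]{Vi} O. Villamayor, \emph{Hypersurface singularities in positive characteristic}, Adv. Math. 213 (2007).
\bibitem[W]{W} J. W{\l}odarczyk, \emph{Functorial resolution by torus actions}, arXiv:2203.03090.
\bibitem[YZZ]{YZZ} J. Yang, I. Zachos, Z. Zhao, \emph{Regular integral models of Shimura varieties and a conjecture of Pappas}, arXiv:2610.09475.
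\bibitem[Z12]{Z12} W. Zhang, \emph{On arithmetic fundamental lemmas}, Invent. Math. 188 (2012).
\bibitem[ZZ]{ZZ} Z. Zhang, \emph{Maximal parahoric arithmetic transfers, resolutions and modularity}, Duke Math. J. 174 (2025).
\end{thebibliography}
\end{document}
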